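\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{strategy}[theorem]{Strategy}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\T}{\mathbb Z_L^d}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\sB}{\mathsf B}\newcommand{\sH}{\mathsf H}\newcommand{\sT}{\mathsf T}
\newcommand{\ff}{\mathfrak f}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
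\newcommand{\e}{\varepsilon}\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\OO}{O}
\begin{document}
\title{Bulk universality of random band matrices with fixed band width\\ in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Gaussian random band matrices, real symmetric or complex Hermitian, on the torus $(\mathbb Z/L\mathbb Z)^d$ with $d\ge3$. The band width $W$ is a large constant, which stays fixed as $L\to\infty$. We prove that at every bulk energy the local eigenvalue statistics converge to those of the GOE or GUE, and that the eigenvectors near this energy satisfy quantum unique ergodicity. Earlier universality results require $W\ge L^\e$. The same proof gives GOE statistics for the Anderson model with a Gaussian potential of fixed small strength.
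\end{abstract}

\tableofcontents

\section{Introduction}

A random band matrix describes a quantum particle that hops at random over distances up to $W$ on a lattice of side $L$. Like the Anderson model \cite{And}, it is expected to have a metallic phase when $d\ge3$. The conjecture is that, once $W$ exceeds a constant, the bulk eigenvectors spread over the whole lattice and the eigenvalues follow Wigner--Dyson statistics, however large $L$ is; see \cite{Spe} and the introductions of \cite{YYY2,DYYY3}. In the localized phase the statistics are Poisson instead \cite{Min}.

The transition in $d=1$ is now well understood \cite{YY,ER,Dro,FZ,GR}. For $d\ge8$, Yang, Yau and Yin \cite{YYY1,YYY2} used the $T$-expansion to prove weak delocalization and quantum diffusion when $W\ge L^\e$. Universality for $W$ above a power of $L$ followed in \cite{XYYY}. Delocalization, quantum unique ergodicity (QUE) and universality for $W\ge L^\e$ were proved for $d=2$ in \cite{DYYY2} and for $d\ge3$ in \cite{DYYY3}. Lai and Yang \cite{LY} proved delocalization for polylogarithmic $W$ in $d=2$.

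All of these delocalization results need $W\to\infty$ with $L$, because they control the resolvent at every site. At fixed $W$ the lattice contains atypical regions of every size, and no such control can be expected; compare \cite[Theorem 1.5]{LY}. A recent preprint of OpenAI \cite{OAI1} deals with these regions for the Anderson model with a weak uniform potential, and obtains absolutely continuous spectrum on an interval near the band edge. The spectral type does not determine the eigenvalue statistics. GOE statistics for random Schr\"odinger operators have been obtained on long boxes with vanishing disorder \cite{VV} and on random regular graphs \cite{OAI2}. In this paper we prove Wigner--Dyson statistics on the lattice, with all parameters of the model fixed as the volume grows.

\subsection{The model and main results}

Let $\T=(\mathbb Z/L\mathbb Z)^d$ and $N=L^d$. We write $|x-y|$ for the periodic $\ell^\infty$ distance and $\sB(x,R)=\{y:|y-x|\le R\}$.

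\begin{assumption}[Random band matrix]\label{ass}
Let $\beta\in\{1,2\}$. The matrix $H=(h_{xy})_{x,y\in\T}$ is Hermitian, and its entries are independent centered Gaussian variables up to symmetry. They are real if $\beta=1$, and $\E h_{xy}^2=0$ for $x\ne y$ if $\beta=2$. The variance $s_{xy}=\E|h_{xy}|^2$ is a function of $x-y$ that does not depend on $L$. It satisfies $\sum_ys_{xy}=1$ and, for a constant $c_S>0$,
\[
c_SW^{-d}\mathbf 1_{|x-y|\le c_SW}\le s_{xy}\le c_S^{-1}W^{-d}\mathbf 1_{|x-y|\le W}.
\]
\end{assumption}

Let $\lambda_j$ and $u_j$ be the eigenvalues and normalized eigenvectors of $H$. Let $\rho_L$ be the density of $N^{-1}\E\sum_j\delta_{\lambda_j}$. We denote by $\mathrm{Sine}_\beta$ the bulk limit of the GOE ($\beta=1$) or GUE ($\beta=2$), with density one.

\begin{theorem}[Bulk universality]\label{main1}
Fix $d\ge3$ and $\kappa,c_S>0$. There is $W_0=W_0(d,\kappa,c_S)$ such that the following holds under Assumption \ref{ass}, for every fixed $W\ge W_0$ and every fixed $|E|\le2-\kappa$. We have $\liminf_L\rho_L(E)>0$, and
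\[
\sum_j\delta_{N\rho_L(E)(\lambda_j-E)}\longrightarrow\mathrm{Sine}_\beta\qquad\text{in distribution as }L\to\infty .
\]
All correlation functions converge vaguely as well.
\end{theorem}

\begin{theorem}[QUE and delocalization]\label{main2}
In the same setting, fix $T>0$ and let $\mathcal J=\{j:|\lambda_j-E|\le T/N\}$. For any deterministic sets $I=I_L\subset\T$,
\begin{equation}\label{que}
\max_{j\in\mathcal J}\Big|\sum_{x\in I}|u_j(x)|^2-\frac{|I|}N\Big|\longrightarrow0\quad\text{in probability}.
\end{equation}
Moreover,
\begin{equation}\label{deloc}
\lim_{K\to\infty}\limsup_{L\to\infty}\E\sum_{j\in\mathcal J}\sum_x|u_j(x)|^2\,\mathbf 1\big(N|u_j(x)|^2>K\big)=0 .
\end{equation}
\end{theorem}

The model enters the proof essentially only through one initial estimate, so we also obtain the following.

\begin{theorem}[Anderson model]\label{main3}
Fix $d\ge3$ and $\kappa>0$. Let $H$ be the adjacency matrix of $\T$ plus an i.i.d.\ $\mathcal N(0,\lambda^2)$ potential. There is $\lambda_0(d,\kappa)>0$ such that, for every fixed $0<\lambda\le\lambda_0$ and $\kappa\le|E|\le2d-\kappa$, the conclusions of Theorems \ref{main1} and \ref{main2} hold with $\beta=1$.
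\end{theorem}

We use the Gaussian law throughout, and we obtain no rate of convergence. Theorem \ref{main2} concerns the eigenvectors near a given energy, not all bulk eigenvectors at once. Apart from classical inequalities, the results we quote are the eigenvalue counting estimates of \cite{CGK} and the universality of Dyson Brownian motion \cite{LSY}.

\subsection{Main ideas}

We reveal the randomness gradually and replace the unrevealed part by a complex self-energy, as in the flow method of \cite{SW,DY,YY}. By Ward's identity, the squares $|G_{xy}|^2$ of the resolvent entries form an electrical network. Instead of expanding the $T$-equation \cite{EKYY,YYY2} for this network, we bound its resistance. The fluctuations of the resistance are small relative to its size as long as the resistance is small and the rows of $G$ are spread out. Where these bounds fail, we wait until a much smaller spectral scale and then reveal all the randomness near the failure. The sites involved are called \emph{closed}.

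This multiscale architecture appears in \cite{OAI1}, and we do not claim it as new. In particular, \cite{OAI1} tracks the inverse Laplacian of the network, the entrywise square of $G$, and the fourth moments of its rows (see also \cite{BDH}). It also uses regularized projection weights to choose the sites to close. Its conclusion does not cover our models or give the estimates we need. We therefore prove a continuous-time version from the beginning, which allows off-diagonal noise and complex entries.

Two further steps lead to the eigenvalue statistics. First, we show that on the eigenvectors near $E$ the last part of the diagonal noise has the covariance of a GOE or GUE matrix plus a scalar. The error is a power of $N$ even in very small spectral windows, because the deviation from this covariance obeys a closed system of linear inequalities. As in \cite{XYYY}, we can then compare with Dyson Brownian motion. This gives universality for a generalized eigenvalue problem that ignores the closed sites.

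Second, the closed sites have positive density and carry no resolvent bound. We show by a finite-dimensional argument that they hide no eigenvectors, and that all eigenvectors near $E$ put the same fraction of their mass on them. The two eigenvalue problems then differ only by a scale factor.

\medskip
The paper is organized as follows. Section \ref{sec tools} introduces the basic tools, and Section \ref{sec flow} proves the flow estimate. Section \ref{sec msa} gives the multiscale construction based on three lemmas, which are proved in Section \ref{sec lemmas} and Appendix \ref{app ini}. Section \ref{sec iso} proves the covariance estimate. Section \ref{sec main} proves the main theorems, using a lemma from Appendix \ref{app dbm}.

\section{Resolvent tools}\label{sec tools}

Write $H=H_0+V$, where $V$ is diagonal with i.i.d.\ $\mathcal N(0,\tau_0)$ entries and is independent of $H_0$.
\begin{itemize}
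\item For band matrices, $\tau_0=c_SW^{-d}/2$ and $m_0=(-E+\ii\sqrt{4-E^2})/2$.
\item For the Anderson model, $\tau_0=\lambda^2$ and $W=1$, and $m_0$ is the diagonal entry of the free resolvent on $\mathbb Z^d$ at $E+\ii0$.
\end{itemize}
In both cases $\im m_0\asymp1$. Let $\mathbb D=\{w:|w-m_0|\le\im m_0/2\}$. Until Section \ref{sec iso}, constants do not depend on $W$, $\lambda$ or $L$.

\begin{definition}[Stochastic domination]
Let $\tau$ be a small parameter. An event holds with high probability (w.h.p.) if, for every $p$, it fails with probability at most $\tau^p$ when $\tau$ is small enough. We write $\xi\prec\zeta$ if $|\xi|\le\tau^{-\e}\zeta$ w.h.p.\ for every $\e>0$. A quantity is negligible if it is $\OO(\tau^p)$ for every $p$.
\end{definition}

All index sets will have size at most $\tau^{-C}$. A continuous Hilbert space valued martingale with quadratic variation at most $v$ moves by $\prec\sqrt v$. If a matrix process $X$ has martingale part $\sum_jX_j\dd b_j$, then the second order It\^o term of $\tr(XX^*)^p$ is at most
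\begin{equation}\label{schatten}
C_p\Big\|\sum_j(X_jX_j^*+X_j^*X_j)\Big\|\tr(XX^*)^{p-1}.
\end{equation}
In particular, if the norm in \eqref{schatten} is at most $v$, the martingale part moves by $\prec\sqrt v$ in operator norm during a time $\OO(\log\tau^{-1})$.

Let $\cA$ be a Hermitian matrix on a finite set $\Omega$, real if $\beta=1$. Let $Z$ be diagonal with $\Gamma=\im Z>0$, and put $G=(\cA-Z)^{-1}$. Ward's identity gives
\begin{equation}\label{ward}
M:=\frac{G-G^*}{2\ii}=G\Gamma G^*=G^*\Gamma G,\qquad\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1 .
\end{equation}
For a real function $f$, viewed also as a diagonal matrix, define the Dirichlet form
\begin{equation}\label{dirichlet}
\cE(f)=\frac12\sum_{x,y}\Gamma_x\Gamma_y|G_{xy}|^2(f_x-f_y)^2=\frac12\|\Gamma^{1/2}[G,f]\Gamma^{1/2}\|_{\HS}^2,\qquad[G,f]=G[f,\cA]G .
\end{equation}

\begin{definition}[Control parameters]\label{def control}
Suppose we are given a set $\cO\subset\Omega$ of \emph{active} sites, a number $u$ with $\Gamma_x\asymp u$ on $\cO$, and $m:\cO\to\mathbb D$. Put $D_x=G_{xx}-m_x$ and
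\[
\theta=\max_{x\in\cO}|D_x|,\qquad q=\max_{x\in\cO}\,u\sum_{y\in\cO}\big(|G_{xy}|^4+|G_{yx}|^4\big).
\]
A \emph{kernel} is an entrywise product $uG_1\circ G_2$ restricted to $\cO$, where $G_1,G_2\in\{G,\overline G,G^\top,G^*\}$. For $\beta=1$ we identify $G^\top$ with $G$. The kernels $\cP=uG\circ\overline G$ and $\cP^\top$ are \emph{diffusive}, and the others are \emph{oscillatory}. Let $\ff$ be the largest operator norm of an oscillatory kernel.
\end{definition}

If $\theta\lesssim1$, then by \eqref{ward} all kernels have bounded absolute row and column sums.

\begin{definition}[Resistance bound]
We say that $\cE$ has \emph{type} $(t,\delta)$ if
\[
\langle f,g\rangle^2\le\big(t\|g\|_2^2+\delta\|g\|_1^2\big)\,\cE(f)
\]
for all real $f,g$ supported in $\cO$. When $\cO=\Omega$ we require this only if $\sum_xg_x=0$.
\end{definition}

Let $\cL$ be the symmetric matrix of $\cE$ on functions supported in $\cO$, so that $\|\cL\|\le2$. The definition says that $\langle g,\cL^{-1}g\rangle\le t\|g\|_2^2+\delta\|g\|_1^2$. When $\cO=\Omega$, inverses and form inequalities are understood on vectors of sum zero.

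\begin{lemma}\label{lem trunc}
Suppose $\|f\|_6^2\le\Sigma\,\cE(f)$ for all $f$ supported in $\cO$, after subtracting a constant from $f$ if $\cO=\Omega$. If $\cE+\mu\|\cdot\|_2^2$ has type $(t,\delta)$ and $\mu\Sigma^3\le\delta^2$, then $\cE$ has type $(6t,6\delta)$.
\end{lemma}
\begin{proof}
Let $\cE(f)=1$ and $f_1=\operatorname{sgn}(f)(|f|-\sqrt\delta)_+$. Then $\cE(f_1)\le1$, $\mu\|f_1\|_2^2\le\mu\delta^{-2}\|f\|_6^6\le1$ and $\|f-f_1\|_\infty\le\sqrt\delta$. Apply the hypothesis to $f_1$.
\end{proof}

\begin{lemma}\label{lem pert}
Let $\cO=\Omega$ and $\theta\lesssim1$, and change $Z$ by $\OO(\e u)$ with $\e$ small. Then the entries of $G$, the kernels (in norm) and $q^{1/4}$ change by $\OO(\e)$. The forms $M$ and $\cE$ change by factors $1+\OO(\e)$.
\end{lemma}
\begin{proof}
The new resolvent is $G'=G+GXG$ with $\|X\|\lesssim\e u$. So the entries change by $\OO(\e)$, and the rows and columns by $\OO(\e u^{-1/2})$ in $\ell^2$. Also $G'=(1+GX)G=G(1+XG)$, which we insert in \eqref{ward} and \eqref{dirichlet}.
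\end{proof}

\begin{lemma}\label{lem weak}
Let $G=(V+B)^{-1}$, where $B$ is a fixed matrix with $\im B\le0$ and $V$ is diagonal with independent Gaussian entries of variance at least $\tau$. Then $\P(|G_{xy}|>t)\lesssim\tau^{-1/2}t^{-1}$.
\end{lemma}
\begin{proof}
For $x=y$ this follows from Schur's formula. For $x\ne y$, use $G_{xy}G_{yx}=G_{yy}(G_{xx}-G^{(y)}_{xx})$, where $G^{(y)}$ is the resolvent of the minor, together with $|G_{xy}-\overline G_{yx}|^2\le4|G_{xx}G_{yy}|$.
\end{proof}

\section{Flow estimate}\label{sec flow}

\begin{definition}[Flow]\label{def flow}
Let $u=\tau e^{-s}$, and let $S=(s_{xy})$ be a variance matrix on $\cO$ of one of two kinds.
\begin{itemize}
\item \emph{Diagonal noise:} $S$ is the identity.
\item \emph{Band noise:} $\cO=\Omega$ is a torus, and $S$ is symmetric, stochastic and positive semidefinite, with $s_{xy}\lesssim W^{-d}\mathbf 1_{|x-y|\le W}$. In this case we only consider $u\gtrsim W^{-d}$.
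\end{itemize}
Let $\cA$ perform a matrix Brownian motion of class $\beta$ with $\E|\dd\cA_{xy}|^2=us_{xy}\dd s$. On $\cO$ put
\[
Z=u\diag(Sm),\qquad\dot m_x=\pi(G_{xx})-m_x,
\]
where $\pi$ is the nearest point projection onto $\mathbb D$. Off $\cO$, the matrix $Z$ does not change. Let $\Upsilon=\max_xW^{-d}\|G|_{\sB(x,2W)}\|_{\HS}$ for band noise, and $\Upsilon=0$ for diagonal noise.
\end{definition}

\begin{lemma}[Flow estimate]\label{lem flow}
Fix $C_0,c_0>0$. Let $|\cO|\le\tau^{-C_0}$ and $s_*\le C_0\log\tau^{-1}$. Let $\delta(s)>0$ be Lipschitz with $e^{s/4}\delta(s)$ nondecreasing; for band noise let $\delta$ be constant. Suppose that
\[
\wt\delta(s):=\delta(s)+\mathbf 1_{\cO=\Omega}(u|\cO|)^{-1}\le\tau^{c_0}\qquad\text{for }s\le s_* .
\]
At time $0$, suppose that $|m_x-m_0|\le\im m_0/4$, that $q,\theta,\ff,\Upsilon\le\delta(0)$, and that $\cE$ has type $(C_0e^{s/2}/\tau,\delta(s))$ for every $s\le s_*$. Then, uniformly in $s\le s_*$ and $x,y\in\cO$,
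\begin{equation}\label{flow1}
q+\theta^3+\ff^6\prec\wt\delta(s),\qquad|G_{xy}(s)-G_{xy}(0)|+|m_x(s)-m_x(0)|\prec\sup_{s'\le s}\wt\delta(s')^{1/3}.
\end{equation}
Let $\e=\tau^{c_0/100}$, $\nu=\Gamma\im m$ and $\chi=(u/\tr\nu)^{1/2}\im m$. Then w.h.p., for all $s\le s_*$ and all real $h$,
\begin{align}
\cL_s^{-1}&\le(1+3\e)(\cL_0^{-1}+\nu^{-1}),\label{flow2}\\
\langle h,\cP h\rangle&\le C(\e+e^{-s/2})\|h\|_2^2+Cu\delta(s)\|h\|_1^2+\mathbf 1_{\cO=\Omega}\langle\chi,h\rangle^2 .\label{flow3}
\end{align}
\end{lemma}

\begin{proof}
Let $\cR_s=\cL_0^{-1}+\int_0^s\nu^{-1}$. We stop the flow when equality is first reached in one of
\begin{equation}\label{stop}
q+\theta+\ff\le\tau^{c_0/10},\qquad\Upsilon\le\delta^{1/3},\qquad\|\cR^{-1/2}\cL^{-1}\cR^{-1/2}\|\le1+\e .
\end{equation}
Up to that time $\pi$ acts trivially, $m$ moves by $o(\e)$, and $\rho_x:=M_{xx}\asymp1$ on $\cO$. Hence \eqref{flow2} holds, and
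\begin{equation}\label{typeS}
\langle g,\cL^{-1}g\rangle\le(1+C\e+Ce^{-s/2})\langle g,\nu^{-1}g\rangle+2\delta\|g\|_1^2 .
\end{equation}
For $f=uh/\Gamma$ we have $u\langle h,\cP h\rangle=\sum_x\Gamma_x\rho_xf_x^2-\cE(f)$. Use $\cE(f)\ge2\langle g,f\rangle-\langle g,\cL^{-1}g\rangle$ with $g=\nu f$, after subtracting the $\nu$-mean of $f$ if $\cO=\Omega$. This gives \eqref{flow3}. It remains to prove \eqref{flow1} and to improve \eqref{stop}.

\medskip\noindent{\bf Step 1: the equation for $G$.}
Write $\dd\cA=\sum_jB_j\dd b_j$ with independent real Brownian motions $b_j$. Each $B_j$ is supported on one pair of entries $(a,b),(b,a)$. By It\^o's formula,
\begin{equation}\label{dG}
\dd G=-\sum_jGB_jG\,\dd b_j+G\cD G\,\dd s,\qquad\cD=2u\diag(SD)+\cD',
\end{equation}
where $\cD'_{ab}=\mathbf 1_{\beta=1}\mathbf 1_{a\ne b}\,us_{ab}G_{ab}$. For $x,y\in\cO$,
\begin{equation}\label{qv}
\sum_j|(GB_jG)_{xy}|^2\lesssim u\sum_{a,b}|G_{xa}|^2s_{ab}|G_{by}|^2\lesssim q .
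\end{equation}
For band noise, \eqref{ward} and the definition of $\Upsilon$ give, for every $G_1$ as in Definition \ref{def control} and every vector $v$,
\begin{equation}\label{block}
\sum_bs_{ab}|(G_1\Gamma^{1/2}v)_b|^2\lesssim\Upsilon\|v\|_2^2,\qquad\big\|(s_{ab}|G_{ab}|)_{a,b}\big\|\lesssim\Upsilon .
\end{equation}
In both cases $\|\cD\|\lesssim u(\theta+\Upsilon)$.

\medskip\noindent{\bf Step 2: the drift of $\cE$.}
Fix $f$ supported in $\cO$. For $a\in\cO$ put
\[
e_a=\sum_x\Gamma_x(|G_{xa}|^2+|G_{ax}|^2)(f_x-f_a)^2,\qquad\zeta^a_b=\sum_yG_{by}\Gamma_y\overline G_{ay}(f_a-f_y).
\]
Then $\sum_a\Gamma_ae_a\le4\cE(f)$, and by \eqref{ward},
\begin{equation}\label{zeta}
\max_{b\in\cO}|\zeta_b^a|^2+u\sum_{b\in\cO}|\zeta_b^a|^2\lesssim e_a .
\end{equation}
The drift of $\cE(f)$ has the following parts.

(i) The change of $\Gamma$ contributes $-\frac12\sum_a\Gamma_ae_a+\OO(\theta)\cE(f)$.

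(ii) We have $[G\cD G,f]=[G,f]\cD G+G\cD[G,f]+G[\cD',f]G$. The first two terms contribute $\OO(\theta+\Upsilon)\cE(f)$. The third occurs only for band noise. It contributes at most $\sum_{a,b}us_{ab}|G_{ab}||f_a-f_b||U_{ba}|$, where $U=G\Gamma[G,f]^*\Gamma G$. By \eqref{block}, $\sum us_{ab}|U_{ba}|^2\lesssim\Upsilon\cE(f)$. Since $s_{ab}\lesssim u$, this contribution is $\OO(\Upsilon^{1/2})\cE(f)$.

(iii) The main It\^o term is $\frac12\sum us_{ab}\Gamma_x\Gamma_y|G_{xa}|^2|G_{by}|^2(f_x-f_y)^2$. Let $\mu_a+\alpha_a$ and $\mu_a-\alpha_a$ be the means of $f$ under the probability vectors $\Gamma_x|G_{xa}|^2/\rho_a$ and $\Gamma_x|G_{ax}|^2/\rho_a$. Then $(\cL f)_a=\Gamma_a\rho_a(f_a-\mu_a)$. Put $w_{ab}=u\rho_as_{ab}\rho_b$ and $w_a=\sum_bw_{ab}=(1+\OO(\theta))\Gamma_a\rho_a$. The term equals
\[
\sum_aw_a\Big(\frac{e_a}{2\rho_a}-(f_a-\mu_a)^2-\alpha_a^2\Big)+\frac12\sum_{a,b}w_{ab}\big[(\mu_a-\mu_b)^2+(\alpha_a+\alpha_b)^2\big].
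\]
Since $(w_{ab})$ is positive semidefinite, the last sum is at least $\sum_aw_a\alpha_a^2$. So the term is at least $\frac12\sum_a\Gamma_ae_a-\langle\cL f,\nu^{-1}\cL f\rangle-C\theta\cE(f)$.

(iv) For real band noise there is also a crossed It\^o term, with $a\ne b$ and with $G_{xa}\overline G_{xb}\overline G_{ya}G_{yb}$ in place of $|G_{xa}|^2|G_{by}|^2$. Write
\[
(f_x-f_y)^2=[(f_x-f_a)-(f_y-f_a)]\,[(f_x-f_b)-(f_y-f_b)]
\]
and sum over $x,y$. By \eqref{block}, the term is at most $C\sum us_{ab}(|M_{ab}|\sqrt{e_ae_b}+|\zeta^a_b\zeta^b_a|)\lesssim\Upsilon\cE(f)$ in absolute value.

Altogether, the drift of $\cL$ is at least $-\cL\nu^{-1}\cL-C(\theta+\Upsilon^{1/2})\cL$.

\medskip\noindent{\bf Step 3: the fluctuation of $\cE$.}
Let $\sum_j\cL^{(j)}\dd b_j$ be the martingale part of $\cL$. By \eqref{dG}, $|(\cL^{(j)}f)_x|$ is bounded by $\Gamma_x|(GB_j\zeta^x)_x|$ plus the corresponding expression for $G^\top$. We estimate the first, and the second is identical. By \eqref{zeta} and the Cauchy--Schwarz inequality,
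\begin{align*}
u^{-1}\sum_j\sum_x\Gamma_x^2|(GB_j\zeta^x)_x|^2&\lesssim u^2\sum_{x,a,b}|G_{xa}|^2s_{ab}|\zeta^x_b|^2\lesssim u\sum_x\sqrt q\,e_x\lesssim\sqrt q\,\cE(f),\\
\sum_j\Big(\sum_x\Gamma_x|(GB_j\zeta^x)_x|\Big)^2&\lesssim\sum_{a,b}us_{ab}\,\rho_a\sum_x\Gamma_x|\zeta_b^x|^2\lesssim\cE(f).
\end{align*}
Combined with \eqref{typeS}, this gives the key bound
\[
\sum_j\cL^{(j)}\cL^{-1}\cL^{(j)}\le C(\sqrt q+\delta)\,\cL .
\]
Hence the drift of $\cL^{-1}$ is at most $\nu^{-1}+C\tau^{c_0/20}\cL^{-1}$. Let $p=\lceil\tau^{-c_0/50}\rceil$ and $\Phi=\tr(\cR^{-1}\cL^{-1})^p$. Since $px^{p-1}(1-x)\le1$ for $x\ge0$, the drift of $\Phi$ is at most
\[
\tr(\cR^{-1}\nu^{-1})+Cp^2\tau^{c_0/20}\Phi\le\tau^{-C}+C\e\,\Phi .
\]
So the stopped value of $\Phi$ has expectation at most $\tau^{-C}$. As $(1+\e)^p$ exceeds every power of $1/\tau$, w.h.p.\ the last bound in \eqref{stop} is not attained.

\medskip\noindent{\bf Step 4: the control parameters.}
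Let $q_x=u\sum_{y\in\cO}|G_{xy}|^4$; the columns are treated in the same way. Put $T_y=|G_{xy}|^2$ and $Y=u\sum_yT_y\sum_j|(GB_jG)_{xy}|^2$. The entries of $\cP$ are nonnegative. So \eqref{qv} and \eqref{flow3}, with $h=T+ST$, give
\[
Y\lesssim u\langle h,\cP h\rangle\lesssim(\e+e^{-s/2})q_x+\wt\delta .
\]
The entries of $G\cD G$ are $\OO(\theta+\Upsilon)$, and its rows have $\ell^2$ norm $\OO((\theta+\Upsilon)u^{-1/2})$. Therefore
\begin{equation}\label{dq}
\text{drift of }q_x\le-q_x+CY+C(\theta+\Upsilon)q_x^{3/4},\qquad\dd\langle q_x\rangle\le Cq_xY\dd s .
\end{equation}

With $F=uG\circ G^\top$, the vector $D$ has drift $-D+2FSD+\OO(\Upsilon)$, and its entries have quadratic variation rate $\OO(q)$. By the Riesz--Thorin theorem, $\|FS\|_{\ell^p\to\ell^p}\lesssim\ff^{2/p}=o(1)$ for every fixed $p\ge2$.

Now let $F=uG_1\circ G_2$ be any kernel. Its drift is
\begin{equation}\label{dF}
-F+\iota FSF+\OO(\theta+\Upsilon),
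\end{equation}
where the error is in operator norm. Here $\iota=1$, except that $\iota=0$ for complex band noise when $G_1,G_2$ both lie in $\{G,G^*\}$ or both lie in $\{\overline G,G^\top\}$. Indeed, the terms with $\cD$ have absolute row and column sums $\OO(\theta+\Upsilon)$. The only other term occurs for band noise. It is $u^2\sum_{a,b}s_{ab}(G_1)_{xa}(G_2)_{xb}(G_1)_{by}(G_2)_{ay}$, or its part with $a=b$ or with $a\ne b$. By \eqref{block}, $\sum_{a,b}s_{ab}|u\sum_xh_x(G_1)_{xa}(G_2)_{xb}|^2\lesssim\Upsilon\|h\|_2^2$, so this term has norm $\OO(\Upsilon)$.

The martingale coefficients of $F$ are sums of matrices $u\sqrt{us_{ab}}\diag((G_1)_{\cdot a})\,G_2\diag((G_1)_{b\cdot})$ and of those with $G_1,G_2$ exchanged. So the norm in \eqref{schatten} is bounded by terms of the form
\begin{equation}\label{FQV}
C\max_a\|u^2G_2\diag(h^a)G_2^*\|,\qquad h^a_y=\sum_bs_{ab}|(G_1)_{by}|^2\quad(y\in\cO).
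\end{equation}
By \eqref{ward}, these are at most $Cu\|\sqrt{h^a}M\sqrt{h^a}\|_{\HS}\lesssim(u\|h^a\|_2^2)^{1/2}\lesssim\sqrt q$.

\medskip\noindent{\bf Step 5: conclusion.}
Fix a large integer $p$ and let
\[
\Psi=\sum q_x^p+\sum_x|D_x|^{3p}+\sum_F\tr(FF^*)^{3p}.
\]
The first sum runs over rows and columns, and the last over oscillatory kernels. By Step 4 and Young's inequality, the drift of $\Psi$ is at most
\[
\big(-2p/3+C_pe^{-s/2}\big)\Psi+C_p|\cO|\big(\wt\delta^p+\Upsilon^{3p}+\theta^{4p}+q^{3p/2}\big).
\]
By \eqref{stop}, $\Upsilon^{3p}\le\wt\delta^p$, and $|\cO|(\theta^{4p}+q^{3p/2})=o(\Psi)$ if $p$ is large. Since $(\log\wt\delta)'\ge-1/4$, the drift of $\Psi/\wt\delta^p$ is at most $C_pe^{-s/2}\Psi/\wt\delta^p+C_p|\cO|$. Optional stopping gives the first bound in \eqref{flow1}, because $p$ is arbitrary. The second follows from \eqref{dG} and \eqref{qv}.

Finally, for band noise, $W^{-d}G|_{\sB(x,2W)}$ has drift $\OO((\theta+\Upsilon)\Upsilon)$ and quadratic variation rate $\OO(q)$ in the Hilbert--Schmidt norm. So $\Upsilon\prec\delta^{1/2}$, and w.h.p.\ the flow is never stopped.
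\end{proof}

\section{Multiscale construction}\label{sec msa}

\subsection{Open and closed sites}

Realize $V_x$ as the endpoint of a Brownian path on $[0,\tau_0]$. A site has \emph{reserve} $u$ if its path has been revealed up to time $\tau_0-u$. It is \emph{open} if $u>0$ and \emph{closed} if $u=0$. An open site carries a number $m_x\in\mathbb D$ and the self-energy $Z_x=um_x$. At closed sites $Z_x=0$.

For $\Lambda\subset\T$, let $G^\Lambda$ be the inverse of the restriction to $\Lambda$ of $H_0+V^{\rm revealed}-E-Z$. Almost surely all principal submatrices of $H-E$ are invertible. So on the open sites of $\Lambda$ we have $G^\Lambda=(\cA-Z)^{-1}$ for a Hermitian Schur complement $\cA$, and Sections \ref{sec tools} and \ref{sec flow} apply.

Link two closed sites if their distance is at most $2W$, and call the components \emph{clusters}. A set is \emph{$\tau$-tame} if every cluster meeting it has at most $\tau^{-2}$ sites, and all off-diagonal entries of $H$ in its rows have modulus at most $\tau^{-1}$.

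\begin{lemma}[Locality]\label{lem loc}
Let $\tau\le\tau_0$ and $\ell\ge\tau^{-8}$. Suppose that $\sB(x,\ell)\subset\Lambda$ is $\tau$-tame and that all open sites have reserve at least $\tau$. If $x$ and $y$ are open, then
\begin{equation}\label{CT}
|G^\Lambda_{xy}|+|G^\Lambda_{yx}|\lesssim\tau^{-1}\exp\big(-\tau^7\min(|x-y|,\ell)\big).
\end{equation}
Suppose $G'$ comes from another such operator, which agrees with the first on $\sB(x,\ell)$ except for the values of $m$. Then, for open $y\in\sB(x,\ell/2)$,
\begin{equation}\label{CT2}
|G^\Lambda_{xy}-G'_{xy}|\lesssim\tau^{-2}\max_{\sB(x,\ell)}|m-m'|+\exp(-\tau^7\ell/3).
\end{equation}
\end{lemma}
\begin{proof}
This is a Combes--Thomas argument. Join sites at distance at most $W$, and contract the $W$-neighborhood of each cluster to a point. Let $\phi$ be the minimum of $\tau^3\ell$ and the graph distance from $x$. Then $\phi(y)\ge\tau^3\min(|x-y|,\ell)-1$, and $\phi$ varies only along edges between open sites of $\sB(x,\ell)$.

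Let $w=\exp(\tau^4\phi)$ and let $\psi$ be the $x$-th column of $G^\Lambda$. Pair the equation for $\psi$ with $w^2\psi$ and take imaginary parts. Since $W^d\lesssim\tau^{-1}$, we get $c\tau\|w\psi\|^2\le|\psi_x|+C\tau^2\|w\psi\|^2$, with norms taken over open sites. This and its transpose give \eqref{CT}.

For \eqref{CT2}, use the geometric resolvent identity for the union of $\sB(x,\ell/2)$ with the cluster neighborhoods that meet it. Its boundary edges join open sites, so \eqref{CT} applies to them.
\end{proof}

\subsection{Regular sites}

We use constants $a\le10^{-3}$ and $K_0\ge100(\im m_0)^{-2}$ from Lemma \ref{lem ini}. We also use large integers $b_1\ll b_2\ll b\ll A$, chosen in this order and depending only on $d$. Put
\[
\tau_{k+1}=\tau_k^A,\qquad R_k=\tau_k^{-b},\qquad P=200dbA,\qquad J=4A,\qquad r_k=200JR_k .
\]
Finally $\tau_0$ is taken small enough, which determines $W_0$ and $\lambda_0$.

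A \emph{state of level $k$} consists of a random set $\Omega_k$ of open sites, all of reserve $\tau_k$, and a function $m:\Omega_k\to\mathbb D$. Given $H_0$, the state and the revealed paths, we require the unrevealed increments to be independent Brownian motions. This is automatic if each decision to reveal depends only on what has already been revealed. For $\varrho\ge1$ let
\[
\cN_\varrho(f)=\sum_{x,y\text{ open},\ |x-y|\le\varrho}(f_x-f_y)^2 .
\]

\begin{definition}[Regular sites]\label{def reg}
In a state of level $k$, let $\tau=\tau_k$, $G=G^{\sB(x,2R_k)}$ and $\cO=\Omega_k\cap\sB(x,R_k)$. The site $x$, open or closed, is \emph{regular} if:
\begin{itemize}
\item[(R1)] $\sB(x,2R_k)$ is $\tau$-tame;
\item[(R2)] $q,\theta,\ff\le\tau^a$, and $|m_y-m_0|\le\sum_{j<k}\tau_j^{a/10}$ on $\cO$;
\item[(R3)] $\cE$ has type $(K_0/\tau,\tau^a)$;
\item[(R4)] $\cN_{\tau^{-3}}(f)\le\tau^{-b_1}\cE(f)$ for all $f$ supported in $\cO$.
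\end{itemize}
\end{definition}

\begin{theorem}[Construction of the states]\label{thm msa}
There are states of all levels $k$ with $R_k^2\le L$ that have the following properties.
\begin{itemize}
\item[(i)] They are translation covariant functions of $H_0$ and the paths. The state at $x$ and the regularity of $x$ depend only on the variables in $\sB(x,r_k)$.
\item[(ii)] A given site is irregular at level $k$ with probability at most $\tau_k^P$.
\item[(iii)] $\Omega_0=\T$ and $\Omega_{k+1}\subset\Omega_k$. Each site of $\Omega_k\setminus\Omega_{k+1}$ is within distance $R_{k+1}$ of a site that is irregular at level $k$.
\end{itemize}
\end{theorem}

The proof uses three lemmas. The first is proved in Appendix \ref{app ini}.

\begin{lemma}[Initial estimate]\label{lem ini}
There are $a,K_0>0$ such that, in the state of level $0$ with $\Omega_0=\T$ and $m\equiv m_0$, a given site is regular w.h.p.
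\end{lemma}

The second turns local regularity into the hypotheses of Lemma \ref{lem flow}. Let $\cO(\Lambda)$ be the set of regular open sites $y$ with $\sB(y,2R_k)\subset\Lambda$.

\begin{lemma}[Gluing]\label{lem glue}
In a state of level $k$, let $\tau=\tau_k$. Suppose that $\Lambda$ has diameter less than $L/4$, or that $\Lambda=\T$ and all sites are regular. Then $G^\Lambda$, with active set $\cO(\Lambda)$, satisfies $q,\theta,\ff\lesssim\tau^a$. For every $s\ge0$, its Dirichlet form has type
\begin{equation}\label{glue1}
\big(Ce^{s/2}/\tau,\ \min(C\tau^a,\tau^{-2b_2}e^{-s/4})\big).
\end{equation}
For $f$ supported in $\cO(\Lambda)$ and $\varrho'\ge\tau^{-3}$,
\begin{equation}\label{glue2}
\|f\|_6^2\le\tau^{-b_2}\cE(f),\qquad\cN_{\varrho'}(f)\le(\varrho')^{C(d)}\tau^{-b_2}\cE(f),
\end{equation}
where a constant is subtracted from $f$ if $\Lambda=\T$.
\end{lemma}

The third allows us to close a few sites about which nothing is known.

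\begin{definition}[Closing rule]\label{def close}
Let $\cO$ and $\cF$ be disjoint sets of open sites, where the sites of $\cO$ have reserve $\tau$. Put $\gamma=\tau^{1/400}$. With the row vectors $\Psi_x=(G_{xy})_{y\in\cF}$, define
\[
\cG=\tau^{20P}+\sum_{x\notin\cF}\Gamma_x\Psi_x^*\Psi_x .
\]
Define $\Psi'_x$ and $\cG'$ in the same way from $G^\top$, and let $\ell_x=\Psi_x\cG^{-1}\Psi_x^*+\Psi'_x(\cG')^{-1}(\Psi'_x)^*$. Let $\ell_*$ be the maximum of $\ell_x$ over the open sites of $\cO$. As long as $\ell_*>\gamma$, perform a \emph{round}: close all sites of $\cO$ with $\ell_x>\ell_*/16$, and recompute. At the end, close $\cF$.
\end{definition}

\begin{lemma}[Closing]\label{lem close}
In Definition \ref{def close}, suppose that $r=|\cF|\le\gamma^{-1/10}$ and that the sites of $\cF$ have reserve at least $\tau$. Suppose that $q\le\gamma^{20}$, that $\theta,\ff\le\gamma^{10}$, and that $\cE$ has type $(K_0/\tau,\tau^{1/6})$. Then the following holds with probability at least $1-\tau^{3P}$. At most $\gamma^{-2}/\tau$ sites of $\cO$ are closed. On the remaining set $\cO'$, the new resolvent satisfies $q,\theta,\ff\lesssim\gamma^{1/2}$. Its Dirichlet form satisfies $\cE'(f)\ge\cE(f)/2$ for $f$ supported in $\cO'$.
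\end{lemma}

\subsection{Proof of Theorem \ref{thm msa}}

\begin{strategy}[From level $k$ to level $k+1$]\label{strat}
Write $\tau=\tau_{k+1}$ and $R=R_{k+1}$. The \emph{flow in $\Lambda$} is the flow of $G^\Lambda$ with diagonal noise and active set $\cO(\Lambda)$. It is driven by the paths, from reserve $\tau_k$ down to reserve $\tau$.

\noindent{\bf Step 1.} Reveal the paths at all regular open sites down to reserve $\tau$. The new $m_x$ is the terminal value at $x$ of the flow in $\sB(x,R)$.

\noindent{\bf Step 2.} Link irregular sites at distance at most $20R$. For each component $\cC$ of diameter at most $30JR$, let $\Lambda_\cC$ be its $7R$-neighborhood. Perform the rounds of Definition \ref{def close} for the terminal resolvent of the flow in $\Lambda_\cC$, with $\cO=\cO(\Lambda_\cC)$ and $\cF=\cC\cap\Omega_k$. Abort if a site at distance more than $R$ from $\cC$ is selected.

\noindent{\bf Step 3.} Close all irregular sites.
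\end{strategy}

The sets $\Lambda_\cC$ are disjoint, and (i) and (iii) are clear. We prove (ii) by induction, in the manner of \cite{FS}, starting from Lemma \ref{lem ini}.

Fix $x$. If the irregular sites in $\sB(x,100JR)$ cannot be covered by $J$ boxes of radius $2r_k$, then there are $J+1$ of them at mutual distances above $2r_k$. By (i), this has probability at most $((CJR)^d\tau_k^P)^{J+1}\le\tau^{2P}$. We exclude this event. We also exclude the negligible event that an entry of $H_0$ in this box exceeds $1/\tau$.

For $A$ large, the box then contains at most $\tau^{-1/4000}$ irregular sites. A cluster that contains a regular site has at most $\tau_k^{-2}$ sites. Hence every cluster meeting $\sB(x,90JR)$ has at most $\tau^{-1/4000}$ sites. A newly closed site touches at most $C/\tau_k$ clusters. So this region remains $\tau$-tame if up to $\tau^{-3/2}$ further sites are closed.

At most one component $\cC$ is within distance $4R$ of $x$, and its diameter is at most $21JR$. Let $\Lambda=\Lambda_\cC$ if there is one, and $\Lambda=\sB(x,3R)$ otherwise. By Lemma \ref{lem glue}, Lemma \ref{lem flow} applies to the flow in $\Lambda$ with $\delta(s)=\min(\tau_k^{a/2},\tau_k^{-2b_2}e^{-s/4})$. The terminal value of $\delta$ is at most $\tau^{1/5}$ for $A$ large. So w.h.p.\ $m$ moves by less than $\tau_k^{a/10}/2$, and at the terminal time $q\le\gamma^{20}$ and $\theta,\ff\le\gamma^{10}$.

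By \eqref{flow2}, the terminal form has type $(K_0/10\tau,\tau^{1/6})$, and it is at least $c\tau$ times the initial form. Since $\tau_k^{-b_2}\le\tau^{-1}$, \eqref{glue2} gives $\cN_{\tau^{-3}}\lesssim\tau^{-3C(d)-2}\cE$. We choose $b_1$ larger than this exponent.

If $\cC$ exists, we apply Lemma \ref{lem close}. By \eqref{CT}, $\ell_y$ stays negligible at distance more than $R$ from $\cC$, so Step 2 is not aborted. In either case, the resulting resolvent on $\Lambda$ satisfies (R1)--(R4) around $x$ with room to spare.

It remains to replace it by the resolvent in Definition \ref{def reg}. For $y\in\sB(x,2R)$, compare the flows in $\Lambda$ and in $\sB(y,R)$. Let $d_j(s)$ be the largest difference of their functions $m$ on $\sB(y,R-j\tau^{-10})$. By \eqref{CT2},
\[
d_{j+1}(s)\le C\int_0^s\big(\tau^{-2}d_j+e^{-\tau^{-3}/3}\big)\qquad(j\ge1).
\]
After $\lceil\tau^{-3}\rceil$ iterations we see that the two values of $m_y$ differ negligibly. By Lemma \ref{lem loc}, so do all resolvent entries that occur in Definition \ref{def reg}. The resistance bound gives $\|f\|_2^2\le\tau^{-C}\cE(f)$, so these errors do not affect (R3) and (R4). Thus $x$ is regular at level $k+1$ with probability at least $1-\tau^P$. \qed

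\section{Proof of Lemma \ref{lem glue} and Lemma \ref{lem close}}\label{sec lemmas}

\subsection{Proof of Lemma \ref{lem glue}}

Write $\cO=\cO(\Lambda)$ and $\varrho=\tau^{-3}$. By Lemma \ref{lem loc}, near a site of $\cO$ the resolvent $G^\Lambda$ differs negligibly from the one in Definition \ref{def reg}, and its entries are negligible beyond distance $\tau^{-8}$. This gives the bounds on $q,\theta,\ff$. It also shows that the conductances $c_{xy}=\frac12\Gamma_x\Gamma_y(|G_{xy}|^2+|G_{yx}|^2)$ satisfy $\sum_yc_{xy}|x-y|^2\lesssim\tau^{-16}$ there.

By (R1), every cube of side $\varrho/10$ near $\cO$ contains an open site. Tile the lattice by cubes with sides between $\varrho/10$ and $\varrho/5$. Given $f$ supported in $\cO$, assign to each cube a value of $f$ at one of its sites in $\cO$, or zero if there is none. The squared gradient norm of this coarse function, and its squared $\ell^2$ distance to $f$, are $\OO(\cN_\varrho(f))$. The lattice Sobolev inequality for $d\ge3$ and a path argument then give
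\begin{equation}\label{coarse}
\|f\|_6^2\le\varrho^C\cN_\varrho(f),\qquad\cN_{\varrho'}(f)\le(\varrho')^C\cN_\varrho(f).
\end{equation}

Next we extend (R4) to functions of large support. Let $R'=\tau^{-b'}$ with $b_1\ll b'\ll b_2$. For $z$ in an $R'$-net define, with sums over open sites,
\[
\alpha_z(f)=\sum_{x,y\in\sB(z,2R'),\,|x-y|\le\varrho}|f_x-f_y|,\qquad e_z(f)=\sum_{x\in\sB(z,3R')}\sum_yc_{xy}|f_x-f_y| .
\]
Suppose $\sB(z,2R')$ meets $\cO$. Let $\phi$ be a cutoff equal to one on this box, supported in $\sB(z,3R')$, with gradient $\OO(1/R')$. Let $h$ be the indicator of a set of open sites. Applying (R4) to $\phi h$ and to $\phi(1-h)$ gives
\[
\alpha_z(h)\lesssim\tau^{-b_1}\Big[e_z(h)+\tau^{-16}(R')^{-2}\min\Big(\sum_{\sB(z,3R')}h,\sum_{\sB(z,3R')}(1-h)\Big)\Big].
\]
By the same tiling and the isoperimetric inequality in a cube, the minimum is at most $\varrho^CR'\sum_{z'\sim z}\alpha_{z'}(h)$. Here $z'\sim z$ means $|z'-z|\le4R'$. So for $b'$ large,
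\[
\alpha_z(h)\le C\tau^{-b_1}e_z(h)+\tau\sum_{z'\sim z}\alpha_{z'}(h).
\]
By the coarea formula this holds for any $f$ supported in $\cO$ in place of $h$. For the other $z$ we have $\alpha_z(f)=0$. Taking $\ell^2$ norms in $z$,
\[
\cN_\varrho(f)\le\sum_z\alpha_z(f)^2\lesssim\tau^{-2b_1}\sum_ze_z(f)^2\lesssim\tau^{-2b_1}(R')^d\,\cE(f).
\]
With \eqref{coarse}, this proves \eqref{glue2} with $b_2$ independent of $b$.

Since $\|g\|_{6/5}^2\le\|g\|_1^{4/3}\|g\|_2^{2/3}$, the first bound in \eqref{glue2} shows that $\cE$ has type $(t,\tau^{-2b_2}t^{-1/2})$ for every $t>0$. This is one half of \eqref{glue1}.

For the other half, take a partition of unity $\sum_i\phi_i^2=1$ with supports of diameter at most $R_k$ and gradients $\OO(1/R_k)$. Then $\sum_i\cE(\phi_if)\le\cE(f)+\mu\|f\|_2^2$ with $\mu=C\tau^{-16}R_k^{-2}$. Applying (R3) to each term of $\langle f,g\rangle=\sum_i\langle\phi_if,\phi_ig\rangle$ shows that $\cE+\mu\|\cdot\|_2^2$ has type $(C/\tau,C\tau^a)$. For $b$ large, Lemma \ref{lem trunc} removes $\mu$. \qed

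\subsection{Proof of Lemma \ref{lem close}}

We close the selected sites one at a time. To close $z$, we run the rest of its path $b$ for time $\tau$, while $Z_z$ decreases linearly to zero. Then
\begin{equation}\label{dclose}
\dd G_{xy}=-G_{xz}G_{zy}(\dd b-D_z\dd t),\qquad z=z(t).
\end{equation}
Since $\sum_{x\notin\cF}\Gamma_x\ell_x\le2r$, a round lasts for time $\OO(r/\ell_*)$. We analyze the first $n_0=\lceil\gamma^{-1/2}\rceil$ rounds. Their total duration is at most $\gamma^{-2}$.

\medskip\noindent{\bf Step 1: stability on $\cO$.}
Let $\Delta=G(t)-G(0)$, and stop if $|\Delta_{xy}|$ reaches $\gamma^5$ for some $x,y\in\cO$. Until then $|D_z|\lesssim\gamma^5$, and for $x\in\cO$,
\begin{equation}\label{flux}
\int|G_{xz}|^4\dd t\lesssim q+\gamma^{18}\lesssim\gamma^{18},\qquad\int|G_{xz}|^2\dd t\lesssim\gamma^8,\qquad\tau\sum_{z\in\cO\text{ closed}}|G_{xz}|^2\lesssim\gamma^8 .
\end{equation}
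The same bounds hold for $G^\top$. So $\Delta_{xy}\prec\gamma^9$ by \eqref{dclose}, and w.h.p.\ we never stop. Let $\Gamma_0$ be the initial value of $\Gamma$. By \eqref{ward} and \eqref{flux}, $\|\Gamma_0^{1/2}G_{\cdot z}\|_2\lesssim1$. Hence \eqref{dclose} also gives, for $x\in\cO$,
\begin{equation}\label{rows1}
\|\Gamma_0^{1/2}\Delta_{\cdot x}\|_2+\|\Delta_{x\cdot}\Gamma_0^{1/2}\|_2\prec\gamma^4,\qquad\|\Gamma_0^{1/2}\Delta\Gamma_0^{1/2}\|_{\HS}\prec\gamma^{-1}.
\end{equation}

\medskip\noindent{\bf Step 2: the number of rounds.}
Consider one round, with initial values $\cG_0,\cG_0',\ell_*$. Put
\[
\wh\Psi_x=\big(\Psi_x\cG_0^{-1/2},\Psi_x'(\cG_0')^{-1/2}\big),\qquad\mathcal B=(\cG_0\oplus\cG_0')^{-1/2}(\cG\oplus\cG')(\cG_0\oplus\cG_0')^{-1/2}.
\]
Consider the sites of $\cO$ that were open at the start of the round. As long as $|\wh\Psi_x|^2\le2\ell_*$ at these sites, \eqref{dclose} and \eqref{flux} show that each $\wh\Psi_x$ moves by $\prec\gamma^4\ell_*^{1/2}$. So w.h.p.\ this bound persists, and at the end of the round $|\wh\Psi_x|^2\le\ell_*/8$ at the surviving sites. The new value of $\ell_*$ is therefore at most $\ell_*/(8\lambda_{\min}(\mathcal B))$.

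For all $x>0$ we have $-\log x\le\log2+2(x-1-\log x)$. It follows that in this round
\begin{equation}\label{potential}
\log\ell_*+2\log\det(\cG\oplus\cG')\quad\text{increases by at most}\quad-\log4+2\tr(\mathcal B-1).
\end{equation}

By \eqref{ward}, $\sum_{x\notin\cF}\Gamma_x|G_{xz}|^2\le\im m_z+C\gamma^5$. So the It\^o term of $\tr\mathcal B$ is compensated by the decrease of $\Gamma_z$. The drift of $\tr\mathcal B$ is at most $C\gamma^5(|\wh\Psi_z|^2+|\wh\Psi_z|\sqrt{\tr\mathcal B})$, and its quadratic variation rate is $\OO(|\wh\Psi_z|^2\tr\mathcal B)$. In each round $\int|\wh\Psi_z|^2\dd t\lesssim r$ and $\int|\wh\Psi_z|\dd t\lesssim r\gamma^{-1/2}$. A further stopping argument gives $\tr\mathcal B\prec r$. Hence the sum of $\tr(\mathcal B-1)$ over up to $n_0$ rounds is bounded above by a quantity that is $\prec r\sqrt{n_0}+n_0r\gamma^4$.

While the rule continues, $\gamma<\ell_*\lesssim\tau^{-1}$ and $\tau^{20P}\le\cG\oplus\cG'\lesssim\tau^{-1}$. So the quantity in \eqref{potential} is $\OO(r\log\tau^{-1})$. Since $r\le\gamma^{-1/10}$, w.h.p.\ the rule ends in fewer than $n_0$ rounds.

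\medskip\noindent{\bf Step 3: closing $\cF$.}
This adds to $G^{-1}$ a diagonal matrix $U$ supported on $\cF$. The new resolvent is $G'=G+\Delta'$, where
\[
\Delta'_{xy}=-\Psi_xX(\Psi_y')^\top,\qquad X=U-UG'U .
\]
The remaining increments on $\cF$ have not been used. So by Lemma \ref{lem weak}, $\|X\|\le\tau^{-6P}$ with probability at least $1-\tau^{4P}$.

Off $\cF$ we have $\|\Gamma^{1/2}\Delta'\Gamma^{1/2}\|\le2$ by \eqref{ward}. It follows that
\[
\|\cG^{1/2}X((\cG')^{1/2})^\top\|\le2+C\tau^{10P-1}\|X\|\le3 .
\]
Since $\ell_x\le\gamma$ on $\cO'$, we obtain for $x,y\in\cO'$, with all norms taken off $\cF$,
\begin{equation}\label{rows2}
|\Delta'_{xy}|\lesssim\gamma,\qquad\|\Gamma^{1/2}\Delta'_{\cdot x}\|_2+\|\Delta'_{x\cdot}\Gamma^{1/2}\|_2\lesssim\gamma^{1/2},\qquad\|\Gamma^{1/2}\Delta'\Gamma^{1/2}\|_{\HS}\lesssim\sqrt r .
\end{equation}
Together with Step 1, this gives the bounds on $q,\theta,\ff$.

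\medskip\noindent{\bf Step 4: the Dirichlet form.}
Let $\Xi$ be the difference between the final and initial matrices $\Gamma^{1/2}G\Gamma^{1/2}$, where the final one vanishes at closed sites. Just before $\cF$ is closed, $\|\Gamma_\cF^{1/2}\cG\Gamma_\cF^{1/2}\|\le2$ by \eqref{ward}. So $\sum_{y\in\cF}\Gamma_y|G_{xy}|^2\le2\gamma$ for $x\in\cO'$, and likewise for $G^\top$. With \eqref{flux}, \eqref{rows1} and \eqref{rows2}, we see that the rows and columns of $\Xi$ indexed by $\cO'$ have norm $\OO(\sqrt{\tau\gamma})$, and that $\|\Xi\|_{\HS}\le\gamma^{-2}$.

Let $f$ be supported in $\cO'$ with $\cE(f)=1$. By the resistance bound and duality, $f=f_1+f_2$ with $\|f_1\|_2^2\le K_0/\tau$ and $\|f_2\|_\infty\le\tau^{1/12}$, both supported in $\cO'$. Hence $\|[\Xi,f]\|_{\HS}\lesssim\gamma^{1/2}+\tau^{1/12}\gamma^{-2}=o(1)$. By \eqref{dirichlet}, $\cE'(f)\ge1/2$. \qed

\section{Isotropy estimate}\label{sec iso}

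From now on $\tau_0$ is fixed and $L\to\infty$. Let $k$ be maximal with $R_k^{100}\le L$, and write $\tau=\tau_k$ and $\Omega=\Omega_k$. Then $\tau^{-100db}\le N\le\tau^{-P/2}$.

By Theorem \ref{thm msa}, a given site is closed with probability at most $\sum_j(3R_{j+1})^d\tau_j^P\le\tau_0$, and the range of dependence is $o(L)$. So with probability $1-o(1)$, all sites are regular and $|\Omega|\ge N/2$. We condition on such a state.

Let $\cA$ be the Schur complement onto $\Omega$ of the revealed part of $H-E$. The Schur complement of $H-E$ itself is $\cA+\sqrt\tau\diag\xi$, where $\xi$ is a standard Gaussian vector. Put
\[
Q=\diag(\im m_x),\qquad\sigma^2=\tr Q^2\asymp N,\qquad M^{(0)}=\im(\cA-\tau\diag m)^{-1}.
\]
With $Q_{ij}=v_i^\top Qv_j$, we consider the quartic form
\begin{equation}\label{quartic}
\cT(v_1,v_2,v_3,v_4)=N\Big[\sum_{x\in\Omega}\prod_{i=1}^4v_i(x)-\sigma^{-2}\big(Q_{12}Q_{34}+Q_{14}Q_{23}+\mathbf 1_{\beta=1}Q_{13}Q_{24}\big)\Big].
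\end{equation}
We also consider bilinear forms
\begin{equation}\label{bilinear}
\cT(v_1,v_2)=v_1^\top Bv_2,\qquad\tr(BM^{(0)})=0 .
\end{equation}
Here $B$ is Hermitian (real if $\beta=1$), has bounded absolute row sums, and may depend on the revealed data.

\begin{lemma}[Local law and isotropy]\label{lem iso}
Let $Y$ be a deterministic Hermitian matrix, real if $\beta=1$, and let $\|Y\|+|\tau'-\tau|\le N^{-2/5}$. Put $\sH=\cA+Y+\sqrt{\tau'}\diag\xi$, and let
\[
\sH\varphi_\alpha=\omega_\alpha Q\varphi_\alpha,\qquad\varphi_\alpha^*Q\varphi_{\alpha'}=\delta_{\alpha\alpha'},
\]
with $\varphi_\alpha$ real if $\beta=1$. Fix $\e>0$. Let $N^\e\le n_*\le N^{0.58}$, $\eta=n_*/N$ and $G_\eta=(\sH-\ii\eta Q)^{-1}$. Then
\begin{equation}\label{locallaw}
\max_x|(G_\eta)_{xx}-m_x|+\|\eta G_\eta\circ G_\eta^\top\|\prec(\tau^{a/2}+n_*^{-1})^{1/6}.
\end{equation}
There is $c_1>0$, independent of $\e$, such that for $n_*\le N^{c_1}$ and for $\cT$ as in \eqref{quartic} or \eqref{bilinear},
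\begin{equation}\label{iso}
\E X\lesssim N^{-c_1},\qquad X:=\sum_{\alpha_1,\alpha_2,\dots}|\cT(\overline\varphi_{\alpha_1},\varphi_{\alpha_2},\dots)|^2\prod_i\frac{\eta}{N(\omega_{\alpha_i}^2+\eta^2)} .
\end{equation}
Here the arguments in the odd slots are conjugated.
\end{lemma}

The point of \eqref{iso} is that the error is a power of $N$, not just of $n_*$.

\begin{proof}
Run the diagonal flow on $\cO=\Omega$ with initial matrix $\cA+Y+\eta\diag(\re m)$, from $u=\tau'+\eta$ to $u=\eta$. The initial resolvent differs from that of Lemma \ref{lem glue} by $\OO(N^{-2/5}\tau^{-2})$ in norm. By \eqref{glue2},
\[
\|[f,Y]\|_{\HS}\lesssim N^{-2/5}N^{1/3}\tau^{-b_2}\cE(f)^{1/2}\ll\tau\,\cE(f)^{1/2}.
\]
So by \eqref{dirichlet}, the two Dirichlet forms are comparable. Thus Lemma \ref{lem flow} applies with $\delta=\tau^{a/2}$.

Write $m(s)$ for the flowing parameter. The terminal resolvent is $(\sH-\ii\eta Q-\eta\diag(m(s_*)-m))^{-1}$, so Lemma \ref{lem pert} gives \eqref{locallaw}. For \eqref{iso}, we stop the flow if a conclusion of Lemma \ref{lem flow} fails. As $X\le N^C$, this event contributes negligibly.

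\medskip\noindent{\bf Step 1: notation.}
Let $n=uN$. We consider the times when $n\le n_0:=\tau^{-a/4}$. Then $q\prec1/n$ and $\theta\le n^{-1/4}$.

Call a pair $(x,z)$ exceptional if $|G_{xz}(0)|+|G_{zx}(0)|>N^{-1/4}/\tau$. Each $x$ lies in $\OO(N^{1/2})$ such pairs, and $u\sum_z|G_{zx}|^2\prec N^{-1/4}$ when the sum is restricted to them. For all other pairs $|G_{zx}|\le n^{-1/4}$, by \eqref{flow1}. Hence for numbers $y_z\prec1$,
\begin{equation}\label{star}
u\sum_z|G_{zx}|^2|y_z|^2\lesssim\frac{\sqrt n}N\sum_z|y_z|^2+N^{-1/5}.
\end{equation}
The same holds for $G^\top$.

Let $\psi^x$ denote the $x$-th column of $\sqrt u\,G_1$. Here $G_1\in\{G,G^*\}$ in an even slot of $\cT$, and $G_1\in\{\overline G,G^\top\}$ in an odd slot. All values $\cT(\psi^{x_1},\psi^{x_2},\dots)$ are $\OO(1+nq)\prec1$. By \eqref{dG},
\begin{equation}\label{dpsi}
\dd\psi^x=-\tfrac12\psi^x\dd s+\sum_z\OO(u\theta)(G_1)_{zx}\psi^z\dd s-\sqrt u\sum_z(G_1)_{zx}\psi^z\dd b_z .
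\end{equation}

For $j\ge0$, choose $j$ disjoint pairs of slots, and choose $G_1$ for each paired slot. Give the two slots of each pair a common index, and give each unpaired slot its own index. Sum $|\cT(\psi^{x_1},\psi^{x_2},\dots)|^2$ over the indices, with weight $1/N$ for a pair and $\im m_x(s)/N$ for an unpaired slot. Let $X_j$ be the total over these finitely many choices.

By \eqref{ward}, an unpaired slot is contracted with $M/N$ or its conjugate, whichever $G_1$ is used in it. In particular, by Lemma \ref{lem pert}, $X\lesssim X_0$ at the terminal time. Let $2r$ be the order of $\cT$, and put $X_j=0$ unless $0\le j\le r$.

\medskip\noindent{\bf Step 2: a closed system.}
We claim that
\begin{equation}\label{system}
\text{drift of }X_j\le C\Big[n^{-1/4}X_j+\sqrt n\,X_{j-1}+(\sqrt n\,X_{j-1}X_j)^{1/2}+\frac{X_{j+1}}n+N^{-1/11}\Big].
\end{equation}
We use \eqref{dpsi} in the paired slots and the equation for $M$ in the unpaired slots. The drift of $M$ lies between $\pm C\theta M$. The coefficient of $\dd b_z$ in $M/N$ is a combination of two matrices of the form $N^{-1}u^{-1/2}\psi^z(\psi^z)^*$. It\^o's formula produces the following terms.

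(i) The term $-\frac12\psi^x$ and the covariation of the two slots of one pair act on the index of that pair by $F-1$, where $F$ is a kernel. Schur's test with the vector $\im m(s)$ gives $\|F\|\le1+C\theta$. So these terms contribute at most $C\theta X_j$. So does the drift of $M$.

(ii) The second term of \eqref{dpsi} gives one slot of a pair a new index $z$. By the Cauchy--Schwarz inequality and $n\theta^2\le\sqrt n$, it contributes at most $C(\sqrt nX_{j-1}X_j)^{1/2}$.

(iii) The quadratic variation coming from the paired slots is at most $C\sqrt nX_{j-1}+CN^{-1/5}$, by \eqref{star}.

(iv) The covariation of slots in two different pairs, with indices $x$ and $y$, has the form
\[
u\sum_z(G_1)_{zx}(G_2)_{zy}\,\cT(\psi^z,\psi^x,\psi^z,\psi^y),
\]
up to the order of the slots. Only one pair is left. By the Cauchy--Schwarz inequality and \eqref{star}, the contribution is at most $C(\sqrt nX_1X_2)^{1/2}+N^{-1/11}$.

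(v) The covariation of two unpaired slots turns them into a pair, with weight $N^{-2}u^{-1}=1/(Nn)$. It contributes at most $CX_{j+1}/n$.

(vi) A covariation of a paired and an unpaired slot occurs only for $j=1$ and $r=2$. It is bounded by sums of the form
\[
CN^{-3}\sum_{x,y,z}|(G_1)_{zx}|\,|\cT(\psi^x,\psi^x,\psi^z,\psi^y)|\,|\cT(\psi^z,\psi^x,\psi^z,\psi^y)|\lesssim n^{-1/4}X_1+N^{-1/5}.
\]
This proves \eqref{system}.

\medskip\noindent{\bf Step 3: initial smallness.}
We have the a priori bounds
\begin{equation}\label{apriori}
X_j\prec n^{j-r}.
\end{equation}
For the first term of \eqref{quartic}, they follow from $N^{-2}\sum|M_{xy}|^4\lesssim q/n$ when $j=0$. When $j=1$, they follow from $\sum h_y|M_{yy'}|^2h_{y'}\lesssim\|h\|_2^2/u\lesssim q$, where $h_y=u|(G_1)_{yx}(G_2)_{yx}|$. For the other terms of \eqref{quartic}, and for \eqref{bilinear}, they follow from $\|M/N\|\lesssim1/n$ and $\tr M/N\lesssim1$.

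For $X_r$ we improve (i). For diagonal noise $\chi$ is a unit vector. Since $\delta n=o(1)$, \eqref{flow3} shows that the Hermitian part of a diffusive kernel is at most $\chi\chi^\top+o(1)$. Oscillatory kernels have norm $o(1)$. So (i) damps every component, except the one along $\chi^{\otimes r}$ when all pairs are diffusive.

Summing a diffusive pair against $\im m(s)$ contracts it with $M$. Hence the undamped component has size
\[
\OO\big(N^{-1}|\tr BM|\big)\qquad\text{or}\qquad\OO\Big(N^{-1}\Big|\sum_xM_{xx}^2-\sigma^{-2}(\tr QM)^2\Big|+n^{-1}\Big).
\]
Both are $\OO(n^{-1/4})$ by \eqref{flow1}. With \eqref{apriori}, the drift of $X_r$ is therefore at most $-X_r/2+n^{-1/3}$. At the time when $n=n_1:=\tau^{-a/8}$, we get $\E X_r\lesssim n_1^{-1/3}$.

\medskip\noindent{\bf Step 4: propagation.}
Let $\Phi=\sum_jn^{3(r-j)/4}X_j$. By Step 3, $\E\Phi\lesssim n_1^{-1/5}$ when $n=n_1$. The weights decrease in time. So by \eqref{system}, the drift of $\Phi$ is at most $Cn^{-1/8}\Phi+N^{-1/20}$. Since $\int n^{-1/8}\dd s\lesssim1$, at the terminal time
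\[
\E X_0\le\E\Phi\lesssim\tau^{a/40}+N^{-1/21}.
\]
As $N\le\tau^{-P/2}$, this proves \eqref{iso} with $c_1=a/(20P)$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}\label{sec main}

Constants may now depend on $W$ and $\lambda$. We use the Wegner and generalized Minami estimates \cite{CGK}, conditionally on $H_0$. For every interval $\mathcal I$, they bound the $j$-th factorial moment of the number of eigenvalues of $H$ in $\mathcal I$ by $C_j(N|\mathcal I|)^j$. In particular,
\begin{equation}\label{tight}
N^{-1}\|(H-E)^{-1}\|_{\HS}\quad\text{is tight.}
\end{equation}
Averages over $\T$ of bounded functions of the state with range $o(L)$ concentrate, by Theorem \ref{thm msa}(i). In particular, $\sigma^2/N$ is deterministic up to $o(1)$ in probability.

\subsection{The generalized eigenvalue problem}

Let $\mathcal W$ be an independent GOE or GUE matrix whose off-diagonal entries have variance one. The following consequence of \cite{LSY} is proved in Appendix \ref{app dbm}.

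\begin{lemma}\label{lem dbm}
Let $t=N^{-1+\e}$ with $0<\e\le1/100$, and let $\sigma^2\asymp N$. Let $\mathsf A$ be a deterministic matrix of class $\beta$ and size $\asymp N$. Suppose that $\im\tr(\mathsf A-\omega-\ii\eta)^{-1}=(1+o(1))\sigma^2$, uniformly for $|\omega|\le N^{-0.42}$ and $N^{-1+\e/2}\le\eta\le N^{-0.42}$. Then the eigenvalues of $\mathsf A+\sqrt t\,\mathcal W/\sigma$, multiplied by $\sigma^2/\pi$, converge to $\mathrm{Sine}_\beta$.
\end{lemma}

\begin{lemma}\label{lem pencil}
For $\sH=\cA+\sqrt\tau\diag\xi$, the points $\sigma^2\omega_\alpha/\pi$ converge to $\mathrm{Sine}_\beta$.
\end{lemma}

\begin{proof}
Let $n_*=N^{c_1/10}$, $\eta=n_*/N$, $\e=c_1/200$ and $t=N^{-1+\e}$. The matrix $\mathcal S=\diag m-\sigma^{-2}(\sum_xQ_xm_x)Q$ is real. With an independent standard Gaussian scalar $\zeta$, define for $0\le v\le t$
\[
\sH_v=\cA+\sqrt{\tau-v}\diag\xi+\sqrt v\,\sigma^{-1}Q^{1/2}(\mathcal W+\zeta)Q^{1/2}-v\mathcal S .
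\]
The difference between the covariances of the two noises is exactly $\cT/N$, with $\cT$ from \eqref{quartic}.

Conditionally on $\mathcal W$ and $\zeta$, Lemma \ref{lem iso} applies w.h.p.\ to every $\sH_v$. It also applies to $\sH_t-\omega Q$ with $\mathcal W$ omitted. Using \eqref{locallaw} on a grid of $\omega$ and $\eta$, we see that $Q^{-1/2}\sH_tQ^{-1/2}$ has the form required in Lemma \ref{lem dbm}. So the assertion holds for $\sH_t$. We now compare $\sH_t$ with $\sH_0=\sH$.

For a function $h$, write $h[\sH_v]=\sum_\alpha h(\omega_\alpha)\varphi_\alpha\varphi_\alpha^*$ and $[h]=\max_x\sum_\alpha|h(\omega_\alpha)||\varphi_\alpha(x)|^2$. Define
\begin{align}
\sT(h,g)&=N^{-2}\sum_{\alpha,\alpha'}h(\omega_\alpha)g(\omega_{\alpha'})\,\cT(\overline\varphi_\alpha,\varphi_\alpha,\overline\varphi_{\alpha'},\varphi_{\alpha'})\nonumber\\
&=\frac1N\sum_xh[\sH_v]_{xx}\,g[\sH_v]_{xx}-\frac1{N\sigma^2}\Big(\sum_\alpha h(\omega_\alpha)\sum_\alpha g(\omega_\alpha)+\frac2\beta\sum_\alpha(hg)(\omega_\alpha)\Big).\label{sT}
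\end{align}
Then $|\sT(h,g)|\lesssim[h][g]$.

Take finitely many points $z_i=w_i/N$, where the $w_i$ are fixed, nonreal, and closed under conjugation. Put $h_i=(\omega-z_i)^{-1}$ and $g_i=h_i^2/N$. Let $F$ be a smooth function, bounded together with its derivatives, of the variables $N^{-1}\sum_\alpha h_i(\omega_\alpha)$. Gaussian integration by parts gives
\begin{equation}\label{compare}
\frac{\dd}{\dd v}\E F=-N\,\E\Big[\frac12\sum_{i,j}\partial_{ij}F\;\sT(g_i,g_j)+\sum_i\partial_iF\,\Big(\sT(h_i,g_i)-\frac1N\tr\mathcal Sg_i[\sH_v]\Big)\Big].
\end{equation}

Let $h_i^\circ=(\omega-\ii\eta)^{-1}+(z_i-\ii\eta)(\omega-\ii\eta)^{-2}$ and $g^\circ=N^{-1}(\omega-\ii\eta)^{-2}$. By \eqref{locallaw} at the scales $\eta$ and $t$, w.h.p.
\[
[g_i]\lesssim N^\e,\qquad[g^\circ]\lesssim n_*^{-1},\qquad[h_i-h_i^\circ]\lesssim(n_*N^\e)^{1/2},\qquad\sum_\alpha|\omega_\alpha-\ii\eta|^{-2}\lesssim N/\eta .
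\]
Moreover $|h_i-h_i^\circ|+|g_i-g^\circ|\lesssim n_*\eta^2|\omega-\ii\eta|^{-3}$. So the Cauchy--Schwarz inequality gives
\[
|\sT(h_i-h_i^\circ,g_i-g^\circ)|+|\sT(g_i-g^\circ,g_j-g^\circ)|\lesssim n_*^3X^{1/2},
\]
with $X$ from \eqref{iso}. The terms $\sT(h_i-h_i^\circ,g^\circ)$, $\sT(g_i,g^\circ)$ and $\sT(g^\circ,g^\circ)$ are $\OO(N^\e n_*^{-1/2})$.

It remains to treat $\sT(h_i^\circ,g_i)$. By \eqref{locallaw}, the diagonal of $h_i^\circ[\sH_v]$ differs from $m$ by $\OO(n_*^{-1/7})$ in root mean square. Also $|h_i^\circ|\lesssim1/\eta$. Hence \eqref{sT} gives
\[
\sT(h_i^\circ,g_i)=N^{-1}\tr\mathcal Sg_i[\sH_v]+\OO(N^\e n_*^{-1/7}).
\]
Integrating \eqref{compare}, we find that $\E F$ changes by $\OO(N^\e n_*^3N^{-c_1/2}+N^{2\e}n_*^{-1/7})=o(1)$.

At $v=0$, the numbers $1/\omega_\alpha$ are the eigenvalues of $Q^{1/2}(H-E)^{-1}Q^{1/2}$ on $\Omega$. So $\sum_\alpha(1+N^2\omega_\alpha^2)^{-1}$ is tight by \eqref{tight}. By the comparison, it is tight at $v=t$ too. Every compactly supported continuous function is a limit of linear combinations of the functions $\im(x-w)^{-1}$, in the norm $\sup_x(1+x^2)|\cdot|$. So the two point processes have the same limit.
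\end{proof}

From now on, $\omega_\alpha$ and $\varphi_\alpha$ refer to $v=0$. With the same $n_*$ and $\eta$, \eqref{iso} implies
\begin{equation}\label{window}
\sum_{|\omega_{\alpha_1}|,|\omega_{\alpha_2}|,\ldots\le\eta}|\cT(\overline\varphi_{\alpha_1},\varphi_{\alpha_2},\dots)|^2\le(2n_*)^4X\longrightarrow0\quad\text{in probability}.
\end{equation}

\subsection{The closed sites}

Let $\mathcal X$ extend a function on $\Omega$ to $\T$ by solving $(H-E)\psi=0$ on the closed sites. This map acts separately on each cluster. Put $\psi_\alpha=\mathcal X\varphi_\alpha$, and extend $Q$ by zero. Schur's formula gives
\begin{equation}\label{schur}
(H-E)\psi_\alpha=\omega_\alpha Q\psi_\alpha,\qquad(H-E)^{-1}=\sum_\alpha\frac{\psi_\alpha\psi_\alpha^*}{\omega_\alpha}+(H_{\Omega^c}-E)^{-1}.
\end{equation}

Call a cluster \emph{$K$-typical} if its size, the norm of the inverse of $H-E$ restricted to it, and the entries of $H$ in its rows are all at most $K$ in modulus. Let $\Pi_K$ be the projection onto $\Omega$ and the $K$-typical clusters.

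By Theorem \ref{thm msa}, with probability tending to one as $j\to\infty$, uniformly in large $L$, the origin is regular at level $j$ and no site of $\sB(0,2R_j)$ is closed later. So the size of the cluster of the origin is tight. Applying Lemma \ref{lem weak} to the finitely many possible clusters of a given size, we get
\begin{equation}\label{typical}
\lim_{K\to\infty}\limsup_{L\to\infty}\P\big((\Pi_K)_{00}=0\big)=0 .
\end{equation}
The next lemma shows that such rare sites carry little spectral weight.

\begin{lemma}\label{lem UI}
The variables $p_x=\im(H-E-\ii/N)^{-1}_{xx}$ are uniformly integrable as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $z=E+\ii/N$. We first show that $1/p_0$ is tight.

Take the $K$ points $\omega_\alpha$ closest to zero, and put $y_x=\sigma^2K^{-1}\sum_\alpha|\varphi_\alpha(x)|^2$ with the sum over these. Then $\sum_xQ_xy_x=\sigma^2$. By \eqref{window}, $\sum_xy_x^2=\sigma^2(1+2/(\beta K)+o(1))$. Hence $\sum_x(y_x-Q_x)^2\lesssim N/K$, and $y_x\ge Q_x/2$ at all but $\OO(N/K)$ open sites.

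By Ward's identity, $|\psi_\alpha(x)|^2\le Np_x\|(H-z)\psi_\alpha\|_2^2$. The variables $N\|(H-z)\psi_\alpha\|_2$ are tight, by Lemma \ref{lem pencil}, \eqref{schur} and \eqref{tight}. By translation invariance, $\lim_{t\downarrow0}\limsup_L\P(0\in\Omega,\ p_0<t)=0$. Let $\Lambda_R$ be the ball of radius $R$ around the origin in the graph of nonzero entries of $H$. Since the size of the cluster of the origin is tight,
\begin{equation}\label{someone}
\lim_{R\to\infty}\lim_{t\downarrow0}\limsup_{L\to\infty}\P\Big(\max_{x\in\Lambda_R}p_x<t\Big)=0 .
\end{equation}

Fix $R$. The restriction of $(H-z)^{-1}$ to $\Lambda_R$ is $G=(V_{\Lambda_R}+B)^{-1}$. Here $B$ is independent of $V_{\Lambda_R}$ and $\im B\le0$. Also $B_{xy}=h_{xy}$ if $x\ne y$ and one of the two sites lies in $\Lambda_{R-1}$. By Lemma \ref{lem weak}, $B$ is tight, and we pass to a limit in law along a subsequence. The nonzero entries of the limiting $B$ almost surely connect $\Lambda_R$.

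For such a $B$, no entry $G_{x0}$ vanishes identically in $V$. To see this, send $V$ to infinity off a shortest path from $x$ to $0$, and expand for large $V$ on the path. Let $\mathcal V$ be the linear span of the columns $G_{\cdot0}$ as $V$ varies. Differentiating in $V_x$ shows that $G_{\cdot x}G_{x0}\in\mathcal V$. So for generic $V$ all columns of $G$ lie in $\mathcal V$, and $\mathcal V$ is the whole space.

If $\im B\ne0$, it follows that $\im G_{00}=(G^*(-\im B)G)_{00}$ is a nonzero rational function of $V$, hence almost surely positive. If $\im B=0$, then all $\im G_{xx}$ vanish. By \eqref{someone}, the second case has arbitrarily small probability for large $R$. So no limit law of $p_0$ has an atom at zero, and $1/p_0$ is tight.

Finally, write $(H-z)^{-1}_{00}=(V_0-\Sigma)^{-1}$ with $\Sigma$ independent of $V_0$. By Lemma \ref{lem weak}, $1/\im\Sigma=|V_0-\Sigma|^{-2}/p_0$ is tight. We have $p_0\le1/\im\Sigma$, and the average of $p_0$ over $V_0$ is bounded. Hence $\E p_0\mathbf 1_{p_0>t}\le C\,\P(1/\im\Sigma>t)$, which proves the lemma.
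\end{proof}

\subsection{Completion of the proof}

For every $x$ we have $\sum_{j\in\mathcal J}N|u_j(x)|^2\le(1+T^2)p_x$. So \eqref{deloc} follows from Lemma \ref{lem UI}.

Let $\mathsf G=N^{-1}(H-E)^{-1}$. By Ward's identity,
\[
N^{-2}\,\E\|(1-\Pi_K)(H-E-\ii/N)^{-1}\|_{\HS}^2=\E\,p_0(1-\Pi_K)_{00}.
\]
Also $\mathsf G=N^{-1}(H-E-\ii/N)^{-1}(1-\ii\mathsf G)$. So \eqref{tight}, \eqref{typical} and Lemma \ref{lem UI} give
\begin{equation}\label{approx1}
\|\mathsf G-\Pi_K\mathsf G\Pi_K\|\longrightarrow0\quad\text{in probability, as }L\to\infty\text{ and then }K\to\infty .
\end{equation}
Since $\|\Pi_K\mathcal X\|\le C_K$, \eqref{schur} gives
\begin{equation}\label{approx2}
\Pi_K\mathsf G\Pi_K=\sum_{|\omega_\alpha|\le\eta}\frac{(\Pi_K\psi_\alpha)(\Pi_K\psi_\alpha)^*}{N\omega_\alpha}+\OO(C_K/n_*).
\end{equation}

The matrix $B_I=\mathcal X^*\mathbf 1_I\Pi_K\mathcal X$ depends only on revealed data and has absolute row sums at most $C_K$. We have $\tr B_IM^{(0)}=\sum_{x\in I}(\Pi_K\mathcal XM^{(0)}\mathcal X^*)_{xx}$. By Lemma \ref{lem loc} and Theorem \ref{thm msa}, the summands agree, up to negligible errors, with a bounded translation invariant field of range $o(L)$. Therefore
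\[
\frac{\tr B_IM^{(0)}}{\tr QM^{(0)}}=\frac{|I|}N\,c_K+o(1)\quad\text{in probability}.
\]
Here $c_K=c_K(L)$ is deterministic, does not depend on $I$, increases with $K$, and satisfies $c\le c_K\le C_K$. Subtract this ratio times $Q$ from $B_I$, and apply \eqref{window} to the resulting form \eqref{bilinear}. We obtain
\begin{equation}\label{gram}
\Big\|\big(\langle\Pi_K\psi_\alpha,\mathbf 1_I\Pi_K\psi_{\alpha'}\rangle\big)_{|\omega_\alpha|,|\omega_{\alpha'}|\le\eta}-\frac{|I|}N\,c_K\Big\|\longrightarrow0\quad\text{in probability}.
\end{equation}
For $I=\T$, this says that the vectors $c_K^{-1/2}\Pi_K\psi_\alpha$ are asymptotically orthonormal. So the eigenvalues of \eqref{approx2} that stay away from zero are asymptotically $c_K/(N\omega_\alpha)$.

Take any subsequence along which $\sigma^2/N\to\overline\sigma$ in probability and $c_K$ converges for every integer $K$. By \eqref{tight} and Lemma \ref{lem pencil}, the limits of $c_K$ are bounded, so they increase to some $c_\infty\in(0,\infty)$. By \eqref{approx1}, Weyl's inequality and Lemma \ref{lem pencil}, the points $N(\lambda_j-E)$ converge to the sine process of class $\beta$ with density $\rho=c_\infty\overline\sigma/\pi>0$. The factorial moment bounds give convergence of all correlation functions.

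In particular, the average of $\rho_L$ over $[E-1/N,E+1/N]$ tends to $\rho$. The mean $N^{-1}\tr V$ is Gaussian with variance $\tau_0/N$ and is independent of $H-N^{-1}\tr V$. So $\rho_L$ is the convolution of a probability measure with this Gaussian, and $|\rho_L''|\lesssim N^{3/2}$. Hence $\rho_L(E)\to\rho$ along the subsequence. Every sequence has such a subsequence, and Theorem \ref{main1} follows.

For $j\in\mathcal J$ we have $u_j=N(\lambda_j-E)\mathsf Gu_j$. By \eqref{approx1} and \eqref{approx2}, the distance from $u_j$ to the span of the $\Pi_K\psi_\alpha$ with $|\omega_\alpha|\le\eta$ tends to zero in probability, uniformly in $j\in\mathcal J$, as $L\to\infty$ and then $K\to\infty$. So \eqref{gram} gives \eqref{que}, which proves Theorem \ref{main2}. All arguments apply to both models, so Theorem \ref{main3} is proved as well. \qed

\appendix

\section{Proof of Lemma \ref{lem ini}}\label{app ini}

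Write $\tau=\tau_0$. There are no closed sites, so (R1) holds w.h.p. By Lemma \ref{lem loc}, we may replace the box in Definition \ref{def reg} by a larger domain. Since $\cN_\varrho(f)\lesssim\varrho^{d+2}\|\nabla f\|_2^2$, condition (R4) follows for large $b_1$ once $\cE(f)\gtrsim\tau^4\|\nabla f\|_2^2$.

\subsection{Random band matrices}

We work on an auxiliary torus of side $\lceil10R_0\rceil$, which does not change the law of $H_0$ in the box. Let $S_2$ be the stochastic matrix with entries proportional to $\prod_i(1-|x_i-y_i|/\lfloor c_SW\rfloor)_+$. It is positive semidefinite. Let $u_1=W^{-c_*}$ for a small constant $c_*$. With $S$ the variance matrix of $H$, define $S_1$ by
\[
S-\tau=(1-u_1)S_1+(u_1-\tau)S_2 .
\]
Then $S_1$ is stochastic and satisfies the bounds of Assumption \ref{ass} up to constants. Since $S_1\ge cS_2$ entrywise, its spectrum lies in $[-1+c,1]$. We build $H_0$ in two steps.

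\medskip\noindent{\bf Step 1: $1\ge u\ge u_1$.}
Run the flow from $\cA=-E$ with $u=e^{-s}$ and noise $S_1$, but keep $m\equiv m_0$ fixed. Initially $G=m_0$. Equation \eqref{dG} holds with the factor $2$ removed.

Let $\Lambda_*=\max_{x,y}|G_{xy}-m_0\delta_{xy}|$. While $\Lambda_*\le1$, the entries of $G$ have drift $\OO(\Lambda_*)$. By \eqref{ward} and \eqref{qv}, their quadratic variation rate is $\OO(W^{-d}/u)$. So Gr\"onwall's inequality gives $\Lambda_*+\Upsilon\prec u^{-C}W^{-d/2}$.

The derivations of \eqref{dF} and \eqref{FQV} did not use that $S$ is positive semidefinite, and \eqref{FQV} is now $\OO(W^{-d}/u)$. By Gr\"onwall's inequality again, a kernel $F$ with initial value $w\in\{1,m_0^2,\overline m_0^2\}$ satisfies
\[
\big\|F-uw\big(1-\iota(1-u)wS_1\big)^{-1}\big\|\prec u^{-C}W^{-d/2}.
\]
Choose $c_*$ so that all these errors are at most $u_1^{12}$ w.h.p. An oscillatory kernel has $\iota=0$ or $w\ne1$. So at $u=u_1$ we have $q,\theta,\ff,\Upsilon\lesssim u_1$.

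Let $\mathcal Q(f)=W^{-d}\sum_{|x-y|\le c_SW/2}(f_x-f_y)^2$. Its Fourier symbol is $\asymp\min(1,W^2|p|^2)$. The estimate for $\cP$ shows that $\cE+u_1^{11}\|\cdot\|_2^2$ dominates the form with symbol $c\min(u_1,W^2|p|^2)$. For $d\ge3$, this form has type $(C/u_1,CW^{-d})$.

W.h.p., any two sites at distance at most $c_SW/2$ are joined by $cW^d$ paths of two steps along which $|\cA_{xy}|^2\ge cW^{-d}$. Hence $\|[f,\cA]\|_{\HS}^2\gtrsim\mathcal Q(f)\gtrsim\|\nabla f\|_2^2$. Also $\|\cA\|\prec1$. So \eqref{dirichlet} gives $\cE(f)\ge u_1^3\|\nabla f\|_2^2$. By the Sobolev inequality and Lemma \ref{lem trunc}, $\cE$ has type $(C/u_1,u_1^{1/2})$.

\medskip\noindent{\bf Step 2: $u_1\ge u\ge\tau$.}
Apply Lemma \ref{lem flow} with band noise $S_2$, small parameter $u_1$ and $\delta=u_1^{1/2}$. At the end, $\cA$ has the law of $H_0-E$. By Lemma \ref{lem pert} we may reset $Z$ to $\tau m_0$. We get $q,\theta,\ff\prec u_1^{1/12}$, which gives (R2) for small $a$.

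By \eqref{flow2}, $\cE(f)\gtrsim\tau u_1^3\|\nabla f\|_2^2$, and $\cE$ has type $(C/\tau,Cu_1^{1/2})$ on the torus. If $g$ is supported in $\sB(x,R_0)$, we make its sum zero by adding a constant on the complement of this box. This at most doubles its $\ell^1$ and $\ell^2$ norms, and (R3) follows. \qed

\subsection{The Anderson model}

We work on $\mathbb Z^d$, where $G$ is the free resolvent at $z=E+\tau m_0$. In terms of Bessel functions,
\[
G_{0x}=\ii\int_0^\infty e^{\ii zt}\prod_{j=1}^d(-\ii)^{x_j}J_{x_j}(2t)\,\dd t,\qquad|J_n(t)|\lesssim\min(1,|t^2-n^2|^{-1/4}).
\]
This gives $\theta\lesssim\tau^{1/2}$. Since $\int_0^\infty|J_n|^3\lesssim(1+|n|)^{-1/2}$, H\"older's inequality gives $|G_{0x}|\lesssim(1+|x|)^{-1/6}$. Splitting the sum at $|x|=\tau^{-1/(2d)}$ and using \eqref{ward}, we get $q\lesssim\tau^{1/(6d)}$.

The Fourier symbol of $F=\tau G\circ G$ is
\[
\wh F(p)=-\tau\iint_{t,t'\ge0}e^{\ii z(t+t')}\prod_jJ_0\big(2|t+t'e^{\ii p_j}|\big)\,\dd t\,\dd t' .
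\]
Let $c(p)=\max_j|\cos(p_j/2)|$. We have $|t+t'e^{\ii p_j}|\ge\max(|t-t'|,(t+t')|\cos(p_j/2)|)$. Integrating first in $t-t'$ and using $d\ge3$, we get $|\wh F(p)|\lesssim(\tau/c(p))^{1/4}$.

Suppose now that $c(p)\le|E|/(8d)$. With $e(p)=2\sum_j\cos p_j$, the symbol $\wh F(p)$ is $\tau$ times the average over $p'$ of $(e(p')-z)^{-1}(e(p-p')-z)^{-1}$. The sum of the two denominators has modulus at least $|E|$. So partial fractions and \eqref{ward} give $|\wh F(p)|\lesssim\tau^{1/2}$. Thus $\ff\lesssim\tau^{1/4}$, and (R2) holds for $a<1/(6d)$.

The same computation with $|t-t'e^{\ii p_j}|$ gives $|\wh\cP(p)|\lesssim(\tau/|p|)^{1/4}$. So $\wh\cP(0)-\wh\cP(p)\ge1/2$ for $|p|\ge C\tau$. Since $1-\cos(jx)\le j^2(1-\cos x)$, the symbol of $\cE$ is at least $c\tau\min(1,|p|^2/\tau^2)$. Hence $\cE$ has type $(C/\tau,C\tau^{d-1})$, and $\cE(f)\gtrsim\tau\|\nabla f\|_2^2$. \qed

\section{Proof of Lemma \ref{lem dbm}}\label{app dbm}

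We use \cite[Theorem 2.2]{LSY}, together with the remark following it for $\beta=2$. Let $\mathsf V$ be a deterministic $n\times n$ matrix with $\|\mathsf V\|\le n^C$. Suppose that the imaginary part of its Stieltjes transform is $\asymp1$ for $|\omega|\le\mathsf g_2$ and $\mathsf g_1\le\eta\le10$, where $\mathsf g_1\ge n^{-1+c}$ and $\mathsf g_2\le n^{-c}$. Let $n^c\mathsf g_1\le\mathsf t\le n^{-c}\mathsf g_2^2$. The theorem states that the correlation functions of $\mathsf V+\sqrt{\mathsf t/n}\,\mathcal W$ at any energy $|\omega|\le\mathsf g_2/2$, unfolded by the density of the free convolution, converge to those of $\mathrm{Sine}_\beta$. Our hypothesis covers only small $\eta$, so we first truncate.

Diagonalize $\mathsf A$, and let $\gamma=N^{-0.45}$. Split the indices according to whether the eigenvalue of $\mathsf A$ lies in $[-\gamma,\gamma]$, and write
\[
\mathsf A+\sqrt t\,\mathcal W/\sigma=\begin{pmatrix}\mathsf M_1&B^*\\B&\mathsf M_2\end{pmatrix}.
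\]
The three blocks are independent, and $\mathsf M_1$ has size $n\asymp N\gamma$. For $|\omega|\le\gamma/2$, the omitted eigenvalues contribute $\OO(N\eta/\gamma)$ to $\im\tr(\mathsf A-\omega-\ii\eta)^{-1}$.

So the quoted theorem applies to $\mathsf M_1/\gamma$, with $\mathsf g_1\asymp N^{\e/2}/n$, $\mathsf t\asymp N^\e/n$ and $\mathsf g_2=N^{-0.01}$. By the defining equation of the free convolution, the eigenvalue density of $\mathsf M_1$ is $(1+o(1))\sigma^2/\pi$ in this range. Thus $\mathsf M_1-\omega_0$ has the asserted limit whenever $|\omega_0|\le\gamma\mathsf g_2/4$. The bound on the one-point function also gives
\begin{equation}\label{trw}
\E\tr w^2\lesssim N^{1.01},\qquad w=(|\mathsf M_1-\omega_0|+1/N)^{-1/2}.
\end{equation}

W.h.p.\ the noise has norm $\OO(\sqrt t)\ll\gamma$. So for $\omega=\OO(1/N)$, the resolvent $\mathsf R(\omega)=(\mathsf M_2-\omega)^{-1}$ satisfies $\|\mathsf R\|\lesssim1/\gamma$ and $\|\mathsf R\|_{\HS}^2\lesssim N/\gamma$. Condition on $\mathsf M_2$, and put $\omega_0=t\sigma^{-2}\tr\mathsf R(0)=\OO(t/\gamma)$. The Schur complement at $\omega$ is
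\[
\mathsf M_1-\omega-B^*\mathsf R(\omega)B=\mathsf M_1-\omega_0-\omega-\Xi+\OO(t|\omega|/\gamma^2),\qquad\Xi=B^*\mathsf R(0)B-\omega_0 .
\]
In the eigenbasis of $\mathsf M_1$, the entries of $\Xi$ are centered with variance $\OO(t^2/(N\gamma))$. By \eqref{trw}, $\|w\Xi w\|_{\HS}\to0$ in probability. This means that $\pm\Xi\le o(1)(|\mathsf M_1-\omega_0|+1/N)$.

Now count the negative eigenvalues of the Schur complement, using the min--max principle. It follows that the eigenvalues of the full matrix within $\OO(1/N)$ of zero agree with those of $\mathsf M_1-\omega_0$ up to $o(1/N)$. \qed

\begin{thebibliography}{99}\small
\bibitem{And} P. W. Anderson, Absence of diffusion in certain random lattices, \emph{Phys. Rev.} 109 (1958).
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.
\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, \emph{J. Stat. Phys.} 135 (2009).
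\bibitem{Dro} R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
\bibitem{DYYY3} S. Dubova, F. Yang, H.-T. Yau and J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, arXiv:2507.20274.
\bibitem{DY} S. Dubova and K. Yang, Quantum diffusion and delocalization in one-dimensional band matrices via the flow method, preprint (2024).
\bibitem{DYYY2} S. Dubova, K. Yang, H.-T. Yau and J. Yin, Delocalization of two-dimensional random band matrices, preprint (2025).
\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin, Delocalization and diffusion profile for random band matrices, \emph{Comm. Math. Phys.} 323 (2013).
\bibitem{ER} L. Erd\H os and V. Riabov, The zigzag strategy for random band matrices, preprint (2025).
\bibitem{FZ} J. Fan and G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
\bibitem{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983).
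\bibitem{GR} P. Ghosal and G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
\bibitem{LY} X. Lai and F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.
\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, \emph{Adv. Math.} 346 (2019), arXiv:1609.09011.
\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{OAI1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, Fixed-energy universality for weak Anderson disorder on random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{SW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).
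\bibitem{Spe} T. Spencer, Random banded and sparse matrices, in \emph{The Oxford Handbook of Random Matrix Theory} (2011).
\bibitem{VV} B. Valk\'o and B. Vir\'ag, Random Schr\"odinger operators on long boxes, noise explosion and the GOE, \emph{Trans. Amer. Math. Soc.} 366 (2014).
\bibitem{XYYY} C. Xu, F. Yang, H.-T. Yau and J. Yin, Bulk universality and quantum unique ergodicity for random band matrices in high dimensions, \emph{Ann. Probab.} 52 (2024).
\bibitem{YYY1} F. Yang, H.-T. Yau and J. Yin, Delocalization and quantum diffusion of random band matrices in high dimensions I: Self-energy renormalization, arXiv:2104.12048.
\bibitem{YYY2} F. Yang, H.-T. Yau and J. Yin, Delocalization and quantum diffusion of random band matrices in high dimensions II: $T$-expansion, arXiv:2107.05795.
\bibitem{YY} H.-T. Yau and J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
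\end{thebibliography}
\end{document}
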